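\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Po}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\Sch}{\mathscr S}
\newcommand{\jp}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Long-range localization at every disorder]{Localization at every disorder and exact eigenfunction decay for long-range operators on $\Z$ with singular random potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random operators on $\Z$ whose real hopping decays faster than every power, for instance like $e^{-\gamma\log^\rho(1+|n|)}$ with $\rho>1$, or like $e^{-\gamma|n|^\beta}$ with $0<\beta<1$. For every H\"older continuous single-site distribution, singular or not, and every disorder strength, we prove pure point spectrum and dynamical localization at all energies. If the distribution has a finite moment, every eigenfunction has exactly the decay rate $\gamma$ of the hopping. This proves both assertions of the Yeung--Oono conjecture for these models. For an arbitrary non-constant potential, including the Bernoulli one, we prove localization at every disorder outside a non-random set of energies of Lebesgue measure zero. The main tool is a Liouville theorem for stationary solutions, which replaces Furstenberg's theorem and needs no transfer matrices.
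\end{abstract}

\maketitle

\section{Introduction}
In one dimension, any amount of disorder localizes the whole spectrum of the Anderson model \cite{And58}. Following the first proofs \cite{GMP77,KS80}, this was shown for singular distributions by Carmona-Klein-Martinelli \cite{CKM87}, and on strips by Klein-Lacroix-Speis \cite{KLS90}. These results for singular distributions rest on the theory of products of random matrices \cite{Fur63,GM89}, which does not apply to a general hopping of infinite range.

This paper concerns the operator
\begin{equation}\label{model}
H_\omega=\varepsilon\Gamma_\phi+V_\omega,\qquad (\Gamma_\phi f)(x)=\sum_{y\in\Z}\phi(x-y)f(y),
\end{equation}
on $\ell^2(\Z)$. Here $\phi$ is real, even and summable, and $\varepsilon>0$ is \emph{arbitrary}. The $V_\omega(x)$ are \emph{i.i.d.}\ with a distribution $\mu$ which is not a point mass. Yeung and Oono \cite{YO87} made the following \textbf{conjecture}: \emph{if $\phi$ decays subexponentially but faster than $1/|n|$, then $H_\omega$ has pure point spectrum and its eigenfunctions decay at the rate of $\phi$, whatever the disorder.}

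The known results fall into three groups.
\begin{itemize}
\item \emph{Large disorder.} Aizenman-Molchanov \cite{AM93} treated absolutely continuous $\mu$. For H\"older continuous $\mu$, Shi \cite{Shi21} treated power-law hopping, and Shi-Wen-Yan \cite{SWY24} treated $|\phi(n)|\le e^{-\gamma\log^\rho(1+|n|)}$. These results hold in any dimension. The eigenfunction estimate of \cite{SWY24} is an upper bound, with a constant smaller than $\gamma/10$ in place of $\gamma$.
\item \emph{Arbitrary disorder, absolutely continuous $\mu$.} Building on the barrier method of Simon-Spencer \cite{SS89}, Jak\v{s}i\'c-Molchanov \cite{JM99} proved pure point spectrum for a class of hoppings of size $O(|n|^{-r})$ with $r>8$. Recently Jiang-Shi \cite{JS26a} reached $r>3/2$ for $\phi(n)=|n|^{-r}$ and uniform $\mu$ (see also \cite{JS26b}). The proofs in \cite{JM99,JS26a} use spectral averaging and the Simon-Wolff criterion \cite{SW86}, both of which need a density.
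\item \emph{Bernoulli potentials.} Liu-Shi-Zhang \cite{LSZ26} proved localization near the spectral edge when the symbol of $\phi$ is rational. They list subexponential and power-law hopping as open.
\end{itemize}

Our starting point is \cite{SWY24}, where localization at all couplings in one dimension and Bernoulli potentials are both pointed out as being out of reach. We settle the first problem for all H\"older distributions and real hopping, and we find the exact decay rate of every eigenfunction (Theorem \ref{thm2}). Only the size of $\phi$ is restricted: nothing is assumed about its sign, its regularity or the shape of its symbol. On the second problem, we prove localization at every coupling outside a null set of energies (Theorem \ref{thm3}).

The main ingredient is a Liouville theorem (Theorem \ref{liou}), valid for every $\mu$. If $(H_\omega-E)g=\delta_0$ has a solution with a bounded fractional mean, then $(H_\omega-E)f=0$ has no non-zero stationary solution. Indeed, such solutions would form a finite-dimensional symplectic space. Resampling one potential would act on this space by a map that is both unipotent and isometric, and this forces all solutions to vanish at the resampled site. The comparison of the two ends of the line in this argument is modelled on the invariance principle of Ledrappier \cite{Led86} and Avila-Viana \cite{AV10}. The unipotent map is the analogue of the quotient of two transfer matrices in the usual application of Furstenberg's theorem.

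The Liouville theorem gives decay of Green's functions with no rate. We upgrade it by an iteration in the spirit of \cite{FS83,ASFH01}. We then eliminate the energy as in \cite{DK89}, using an interval counting device close to that of Chulaevsky \cite{Chu14}. The lower bound on eigenfunctions is a separate argument. It combines the Wiener-Gelfand lemma with a proof that no eigenfunction is orthogonal to a given plane wave.

The paper is arranged as follows. The notations and the main results are in \S\ref{snot} and \S\ref{smain}. We prove an a priori estimate in \S\ref{sap}, the Liouville theorem in \S\ref{sliou}, and the initial estimate in \S\ref{sinit}. The iteration is carried out in \S\ref{siter}. Localization is proved in \S\ref{sloc}, and the exact decay rate in \S\ref{srate}. Two technical proofs are placed in the Appendix.

\section{The Notations}\label{snot}
Our hypotheses are unchanged when $\phi$ is multiplied by a constant, so in the proofs we take $\varepsilon=1$. We usually omit $\omega$. Sequences are real unless stated otherwise.
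\begin{itemize}
\item Let $\jp{x}=1+|x|$. Intervals of sites are subsets of $\Z$, and $B_\ell(x)=[x-\ell,x+\ell]$.
\item Write $(f,g)=\sum_xf(x)g(x)$ and $(\tau^tf)(x)=f(x+t)$. Let $\{\delta_x\}$ be the standard basis.
\item For $q\in\R$, let $\|f\|_q=\sup_x\jp{x}^q|f(x)|$. Let $\Sch$ be the Fr\'echet space of sequences with all these norms finite. Its dual $\Sch'$ consists of the polynomially bounded sequences.
\item Write $\cL=\cL_V=\Gamma_\phi+V-E$, acting pointwise on sequences.
\item For a finite interval $\Lambda$, let $H_\Lambda$ be the restriction of $H$ to $\Lambda$, and let $\G_\Lambda=\G^E_\Lambda=(H_\Lambda-E)^{-1}$. If $E\in\sigma(H_\Lambda)$, every norm of $\G_\Lambda$ is understood to be $+\infty$.
\end{itemize}

\section{Main results}\label{smain}

\begin{defn}
We write $\mu\in\mathscr H(\lambda)$, $0<\lambda\le1$, if $\mu([v,v+\delta])\le C\delta^\lambda$ for all $v\in\R$ and $\delta>0$. The support of $\mu$ may be unbounded.
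\end{defn}

\begin{defn}\label{rate}
A \emph{rate function} is a concave non-decreasing function $\Phi:[0,\infty)\to[0,\infty)$ such that, as $t\to\infty$, $\Phi(t)/\log t\to\infty$ and $\Phi(t)=O(t^\beta)$ for some $\beta<1$. The \emph{decay rate} of a sequence $f$ is
\[
\gamma_\Phi(f)=\liminf_{|x|\to\infty}\frac{-\log|f(x)|}{\Phi(|x|)}.
\]
\end{defn}
Examples are $t^\beta$ with $0<\beta<1$ and, after a bounded modification, $\log^\rho(1+t)$ with $\rho>1$.

Given $s\in(0,1)$ and an integer $m\ge2$, we use throughout the parameters
\begin{equation}\label{par}
\begin{gathered}
p=\frac s{10},\quad \theta=\frac{m+4}s,\quad \kappa=2\theta+m+3,\quad b_0=\frac2s,\quad b=b_0+\kappa,\\
a=2b+\kappa+2,\quad J=\Big\lceil\frac{m+2}p\Big\rceil,\quad L_k=5^k,\quad \ell_k=4JL_k.
\end{gathered}
\end{equation}

\begin{defn}\label{good}
The box $B=B_\ell(x)$ is \emph{$E$-good} if $E\notin\sigma(H_B)$ and
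\[
F(E):=\ell^{-2\theta-2}\sum_{|u|<\ell/2}\G^E_B(x,x+u)^2+\ell^{2m}\sum_{\ell/2\le|u|\le\ell}\G_B^E(x,x+u)^2<1.
\]
Otherwise it is \emph{$E$-bad}. A compact set $K\subset\R$ is \emph{regular} if
\[
\sup_{E\in K}\Po\{B_{\ell_k}(0)\text{ is $E$-bad}\}\le C_K\,\ell_k^{-m-3/2}\quad\text{for all }k\ge0.
\]
\end{defn}

Our estimate on Green's functions is the following.

\begin{thm}\label{thm1}
Assume $|\phi(n)|\le C\jp{n}^{-a}$, and let $\varepsilon>0$ be arbitrary.
\begin{enumerate}
\item If $\mu\in\mathscr H(\lambda)$ with $\lambda>s$, then every compact interval is regular.
\item For any $\mu$ which is not a point mass, there are countably many regular sets whose union has full Lebesgue measure in $\R$.
\end{enumerate}
\end{thm}

It has the following applications.

\begin{thm}\label{thm2}
Let $\Phi$ be a rate function with $\gamma_\Phi(\phi)>0$, and let $\mu\in\mathscr H(\lambda)$ for some $\lambda>0$. Then the following hold for every $\varepsilon>0$.
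\begin{enumerate}
\item Almost surely, $H_\omega$ has an orthonormal basis of eigenfunctions $\psi_j$, its eigenvalues $E_j$ are simple, and $\gamma_\Phi(\psi_j)\ge\gamma_\Phi(\phi)$ for all $j$.
\item For every compact interval $I$ and every $q>0$,
\[
\E\sup_{t\in\R}\big|(e^{-itH_\omega}1_I(H_\omega))(x,y)\big|\le\E\sum_{E_j\in I}|\psi_j(x)\psi_j(y)|\le C_{I,q}\jp{x-y}^{-q}.
\]
\item If $\int|v|^\delta d\mu(v)<\infty$ for some $\delta>0$, then almost surely
\[
\gamma_\Phi(\psi_j)=\gamma_\Phi(\phi)\quad\text{for all }j.
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm3}
Let $\Phi$ be a rate function with $\gamma_\Phi(\phi)>0$, and let $\mu$ be any distribution which is not a point mass. For every $\varepsilon>0$ there is a non-random Borel set $\mathcal Z$ of Lebesgue measure zero with the following property. Almost surely, the range of $1_{\R\setminus\mathcal Z}(H_\omega)$ is spanned by eigenfunctions, and each eigenfunction $\psi$ in it satisfies $\gamma_\Phi(\psi)\ge\gamma_\Phi(\phi)$. Equality holds if $\mu$ has no atoms and has a finite moment of some positive order.
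\end{thm}

\begin{thm}\label{thm4}
Let $|\phi(n)|\le C\jp{n}^{-r}$ and $\varepsilon>0$. If $\mu\in\mathscr H(\lambda)$ and $r>60/\lambda$, then almost surely $H_\omega$ has pure point spectrum, and every eigenfunction satisfies $|\psi(x)|\le C_\psi\jp{x}^{-r+59/\lambda}$. If $r>60$ and $\mu$ is not a point mass, the same holds with $\lambda=1$ outside a non-random null set of energies.
\end{thm}

\begin{rem}
In Theorem \ref{thm3}, the whole spectrum is pure point as soon as the density of states measure gives no mass to $\mathcal Z$. This is the case, for example, if that measure is absolutely continuous. For Bernoulli potentials we do not prove this, so singular continuous spectrum on $\mathcal Z$ is not excluded. We also do not treat complex hopping, or singular distributions with slowly decaying power-law hopping. The constant $60$ is not optimized.
\end{rem}

In \S\S\ref{sap}--\ref{siter} we assume $|\phi(n)|\le C\jp n^{-a}$.

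\section{The a priori estimate}\label{sap}
The proof of Theorem \ref{thm1} uses the regularity of $\mu$ only through the following standard bound (cf.\ \cite{Weg81,AM93,ASFH01}).

\begin{lem}\label{apriori}
Let $\sigma$ be a probability measure on $\R$. Assume one of the following:
\begin{itemize}
\item[(H)] $\mu\in\mathscr H(\lambda)$ with $\lambda>s$;
\item[(L)] $\sigma$ is normalized Lebesgue measure on a compact interval.
\end{itemize}
Then for all finite intervals $\Lambda$ and all $x,y\in\Lambda$,
\begin{equation}\label{ap}
\int\E|\G_\Lambda^E(x,y)|^s\,d\sigma(E)\le C_1.
\end{equation}
In case {\rm(H)}, $C_1$ does not depend on $\sigma$.
\end{lem}

\begin{proof}
Assume (H) and fix $E$. Since $\mu$ has no atoms, all finite restrictions of $H-E$ are almost surely invertible. For $x\ne y$, the block of $\G_\Lambda$ on $\{x,y\}$ is the inverse of ${\rm diag}(V(x),V(y))-A$, where $A$ is real symmetric and depends only on the other potentials.

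Let $n(v_1,v_2)$ be the number of non-positive eigenvalues of ${\rm diag}(v_1,v_2)-A$. In each variable separately, $n$ is monotone and jumps at most once. If $|\G_\Lambda(x,y)|>1/\delta$, then
\[
n(V(x)-\delta,V(y)-\delta)>n(V(x)+\delta,V(y)+\delta).
\]
Changing one variable at a time, we see that $V(x)$ or $V(y)$ lies in an interval of length $2\delta$ determined by the remaining potentials. This has probability at most $C\delta^\lambda$, which gives \eqref{ap}. The case $x=y$ is the same with one variable.

In case (L), Boole's identity and polarization show that $\{E:|\G^E_\Lambda(x,y)|>t\}$ has Lebesgue measure at most $C/t$, for every potential. Since $s<1$, \eqref{ap} follows.
\end{proof}

\section{The Liouville theorem}\label{sliou}
Fix $E\in\R$. Put $\|f\|_*=\|f\|_{-b_0}$, and call $f$ \emph{moderate} if $\|f\|_*<\infty$. Note that
\begin{equation}\label{star}
\|f\|_*^s\le\sum_x\jp x^{-2}|f(x)|^s .
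\end{equation}
For moderate $f,g$, define the Wronskian
\[
W_t(f,g)=\sum_{x<t\le y}\phi(x-y)\big(f(x)g(y)-g(x)f(y)\big).
\]
The sum converges absolutely because $a>2b_0+2$. Closed $\|\cdot\|_*$-balls are compact for pointwise convergence. On such balls, $W_t(f,g)$ and $(\Gamma_\phi f)(x)$ are continuous for pointwise convergence, by dominated convergence. Since $\phi$ is even, for every potential $V$ we have
\begin{equation}\label{green}
W_{t+1}(f,g)-W_t(f,g)=f(t)(\cL_Vg)(t)-g(t)(\cL_Vf)(t).
\end{equation}
If $\cL_Vf$ and $\cL_Vg$ vanish off the origin, then $W_t$ takes one value $W_+$ for $t\ge1$ and one value $W_-$ for $t\le0$. If they vanish everywhere, we simply write $W$.

\begin{defn}
A \emph{stationary family} is a stationary ergodic process $(V,f_1,\dots,f_n)$ indexed by $\Z$, with $n\ge0$, such that $V$ has law $\mu^{\Z}$, $\E|f_i(0)|^s<\infty$, and $\cL_Vf_i=0$ almost surely. An \emph{extension} of it is a stationary family with more solutions which has the given one as a marginal.
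\end{defn}

The $f_i$ need not be functions of $V$. They are almost surely moderate by \eqref{star}. Each $W(f_i,f_j)$ is shift invariant, and hence almost surely constant.

\begin{thm}\label{liou}
Suppose that $V$ can be coupled with a moderate random sequence $g$ such that
\begin{equation}\label{hyp}
\cL_Vg=\delta_0\ \text{almost surely},\qquad \E\liminf_{M\to\infty}\frac1M\sum_{|x|\le2M}|g(x)|^s\le A
\end{equation}
for some $A\in[1,\infty)$. Then all solutions in any stationary family vanish almost surely.
\end{thm}

Call a sample $(V,f_1,\dots,f_n)$ of a stationary family \emph{typical} if:
\begin{itemize}
\item the $f_i$ are moderate solutions, and their Wronskians take the almost sure values;
\item $\sup_{M\ge1}M^{-1}\sum_{|x|\le M}|f_i(x)|^s<\infty$ for each $i$;
\item for both signs, the empirical measures of $\tau^{\pm t}(V,f_1,\dots,f_n)$, $1\le t\le M$, converge weakly to the law of the family.
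\end{itemize}
Almost every sample is typical by Birkhoff's theorem. The next lemma turns the behavior of a solution at $\pm\infty$ into a stationary solution.

\begin{lem}\label{limit}
Let $(V,f_1,\dots,f_n)$ be a typical sample of a stationary family. Let $g_1,\dots,g_k$ be moderate sequences such that each $\cL_Vg_i$ vanishes off the origin. Assume that, for one sequence $M_j\to\infty$,
\[
N(g_i):=\limsup_{j\to\infty}\frac1{M_j}\sum_{|x|\le2M_j}|g_i(x)|^s<\infty\quad\text{for all }i.
\]
Fix a sign. Then the empirical measures of $\tau^{\pm t}(V,f_1,\dots,f_n,g_1,\dots,g_k)$, $1\le t\le M_j$, converge along a subsequence to the law of a stationary process $(\tilde V,\tilde f_1,\dots,\tilde f_n,\tilde g_1,\dots,\tilde g_k)$. Moreover:
\begin{enumerate}
\item almost every ergodic component of this process extends the given family;
\item $\E|\tilde g_i(0)|^s\le N(g_i)$;
\item almost surely, the Wronskian of any two of the limiting solutions equals $W_\pm$ of the corresponding original sequences.
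\end{enumerate}
\end{lem}

\begin{proof}
See Appendix \ref{appA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}]
Several random objects coupled with the same $V$ can be realized together, by drawing them independently given $V$. We do so without further comment. Suppose that some stationary family contains a non-zero solution. We reach a contradiction in four steps.

\smallskip
\noindent\textbf{Step 1: Every solution has a partner.}
Let $f$ be one of the solutions of a stationary family, with $\E|f(0)|^s=1$. We claim that the family has an extension by a solution $h$ such that
\begin{equation}\label{partner}
\E|h(0)|^s\le1,\qquad |W(f,h)|^s\ge\frac1{3A}.
\end{equation}
Let $w_*$ be the supremum of $|W(f,h)|^s$ over all extensions with $\E|h(0)|^s\le1$. We may assume $w_*<\infty$. By homogeneity, $|W(f,h)|^s\le w_*\E|h(0)|^s$ in every extension.

Take a typical sample of the family together with a sample of $g$. Choose $M_j$ realizing the $\liminf$ in \eqref{hyp}. Applying Lemma \ref{limit} and averaging over the ergodic components, we get $|W_\pm(f,g)|^s\le w_*N(g)$. By \eqref{green}, $f(0)=W_+(f,g)-W_-(f,g)$. Hence $|f(0)|^s\le2w_*N(g)$. Taking expectations gives $1\le2w_*A$, which proves the claim.

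\smallskip
\noindent\textbf{Step 2: The solutions form a finite-dimensional space.}
For a family $(V,e_1,\dots,e_d)$ and $c\in\R^d$, put $e_c=\sum_ic_ie_i$ and $\Omega(c,c')=W(e_c,e_{c'})$. Call the family \emph{complete} if, in each of its extensions, each new solution is almost surely equal to $e_c$ for a constant $c$. We claim that there is a complete family for which $\Omega$ is non-degenerate.

Start with the empty family. Suppose we have built $(V,f_1,h_1,\dots,f_n,h_n)$ with a non-degenerate Wronskian matrix, and that it is not complete. Take a solution which shows this. Subtracting a linear combination of the old solutions and normalizing, we obtain an extension by a solution $f_{n+1}$ which is $W$-orthogonal to all the old ones and satisfies $\E|f_{n+1}(0)|^s=1$. Add its partner $h_{n+1}$ from Step 1. The new Wronskian matrix is again non-degenerate.

If this procedure never stops, Kolmogorov's extension theorem puts all $f_i,h_i$ on one probability space, with
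\[
|W(f_i,h_i)|^s\ge\frac1{3A},\qquad W(f_j,h_i)=0\quad(j>i).
\]
By \eqref{star} and Fatou's lemma, $\liminf_i(\|f_i\|_*+\|h_i\|_*)<\infty$ almost surely. Fix such a sample. Along a subsequence $i_k$, the sequences $f_{i_k}$ and $h_{i_k}$ are bounded in $\|\cdot\|_*$ and converge pointwise. Then $W(f_{i_k},h_{i_k})$ and $W(f_{i_{k+1}},h_{i_k})$ have the same limit, which is absurd.

Thus we obtain a complete family $(V,e_1,\dots,e_d)$. Here $d\ge2$, because the empty family is not complete. The function
\[
\mathfrak n(c)=\E|e_c(0)|^s
\]
is continuous and homogeneous of degree $s$. It is positive for $c\ne0$ since $\Omega$ is non-degenerate. Therefore its level sets are bounded.

\smallskip
\noindent\textbf{Step 3: Resampling one potential.}
Let $V'$ be obtained from $V$ by replacing $V(0)$ with a variable of law $\mu$ independent of $(V,e)$. Couple $V'$ with a copy $e'$ of the complete family. Couple $V$ and $V'$ with sequences $g$ and $g'$ as in \eqref{hyp}. Fix a sample, outside a null set, for which $(V,e)$ and $(V',e')$ are typical and $V(0)\ne V'(0)$. Then
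\[
\cL_Ve'_c=(V(0)-V'(0))\,e'_c(0)\,\delta_0 .
\]
Define linear maps $P_\pm$ on $\R^d$ by $\Omega(c,P_\pm c')=W_\pm(e_c,e'_{c'})$.

Apply Lemma \ref{limit} to $(V,e)$ and the sequences $e'_1,\dots,e'_d$. By completeness, in almost every ergodic component $\tilde e'_c$ is a constant linear combination of the $\tilde e_i$. Lemma \ref{limit} (3) identifies this combination:
\begin{equation}\label{ident}
\tilde e'_c=\tilde e_{P_\pm c}\quad\text{almost surely}.
\end{equation}
Both samples are typical, so each of $\tilde e$ and $\tilde e'$ has the law of $e$. Hence $P_+$ and $P_-$ preserve both $\mathfrak n$ and $\Omega$. In particular they are invertible. On the other hand, \eqref{green} gives
\begin{equation}\label{jump}
\Omega\big(c,(P_+-P_-)c'\big)=(V(0)-V'(0))\,e_c(0)\,e'_{c'}(0).
\end{equation}
So $P_+P_-^{-1}=1+\Theta$, where $\Theta$ has rank at most one. This map is symplectic, so its determinant $1+{\rm tr}\,\Theta$ equals $1$. Thus $\Theta^2=0$ and $(1+\Theta)^n=1+n\Theta$. All these powers preserve $\mathfrak n$, so $\Theta=0$. Write $P=P_+=P_-$. By \eqref{jump}, at least one of the vectors $e(0),e'(0)\in\R^d$ vanishes.

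\smallskip
\noindent\textbf{Step 4: Both vectors vanish.}
The two samples play symmetric roles, so suppose $e(0)=0$. Then $\cL_{V'}e_c=0$ for all $c$. Consequently $f=e'_c-e_{Pc}$ solves $\cL_{V'}f=0$, and \eqref{green} gives
\[
e'_c(0)=f(0)=W_+(f,g')-W_-(f,g').
\]
Apply Lemma \ref{limit} to $(V,e)$ and $e'_1,\dots,e'_d,g'$, along a sequence $M_j$ with $N(g')<\infty$. For either sign, \eqref{ident} gives $\tilde f=0$, so $W_\pm(f,g')=0$. Thus $e'(0)=0$ as well.

We have shown that, almost surely, $V(0)\ne V'(0)$ implies $e(0)=0$. Since $\mu$ is not a point mass, the conditional probability of $V'(0)\ne V(0)$ given $(V,e)$ is positive. Hence $e(0)=0$ almost surely. This contradicts the positivity of $\mathfrak n$.
\end{proof}

\section{The initial step}\label{sinit}
For a matrix $M$ indexed by an interval and for $c,c'\in\Z$, put
\[
\|M\|_{c,c'}=\max_{x,y}\frac{|M(x,y)|}{\jp{x-c}^b\jp{y-c'}^b},\qquad
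[M]_{c,c'}=\max_{x,y}\frac{|M(x,y)|}{\jp{x-c}^{b_0}\jp{y-c'}^{b_0}}.
\]
Then $\|M\|_{c,c'}\le[M]_{c,c'}$. Since $b_0s=2$, \eqref{ap} implies
\begin{equation}\label{apw}
\int\E\,[\G^E_\Lambda]_{c,c'}^s\,d\sigma(E)\le C\quad\text{uniformly in }\Lambda,c,c'.
\end{equation}
For $I=[c,c')$, the transmission through $I$ is measured by $X(I)=\|\G_I\|_{c,c'}$. Define
\[
\xi_k(E)=\E\,X([0,L_k))^p .
\]

\begin{thm}\label{init}
Under {\rm(H)} or {\rm(L)}, we have $\int\xi_k\,d\sigma\to0$ as $k\to\infty$.
\end{thm}

\begin{proof}
Regard $E$ as a random variable of law $\sigma$, independent of $V$. We first show that, for fixed $i\ge0$ and $j\ge1$,
\begin{equation}\label{prob}
\G_{[0,L)}(i,L-j)\to0\quad\text{in probability as }L\to\infty.
\end{equation}
Otherwise there is $\eta>0$ such that, along a subsequence, this entry has modulus at least $\eta$ with probability at least $\eta$. Write $\G=\G_{[0,L)}$ and extend its columns by zero. Let $t$ be an independent uniform site in $[L/3,2L/3]$, and set
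\[
V_L=\tau^tV,\quad f_L=\tau^t\G(\cdot,i),\quad h_L=\tau^t\G(\cdot,L-j),\quad g_L=\tau^t\G(\cdot,t).
\]
For large $L$, on $|x|\le L/4$ we have $\cL_{V_L}f_L=\cL_{V_L}h_L=0$ and $\cL_{V_L}g_L=\delta_0$. Summing \eqref{green} from the left end of the box gives $W_0(f_L,h_L)=-\G(i,L-j)$.

At each site, the three sequences have $s$-th moment at most $C_1$. By \eqref{star}, their $\|\cdot\|_*$-norms are tight. So $(E,V_L,f_L,h_L,g_L)$ converges in law, along a further subsequence, to some $(E,V,f,h,g)$. In this limit:
\begin{itemize}
\item $V$ has law $\mu^\Z$ and is independent of $E$;
\item the moment bounds persist;
\item $(V,f,h)$ is stationary conditionally on $E$, since the laws of $t$ and $t+1$ differ by $O(1/L)$ in total variation.
\end{itemize}
Continuity on $\|\cdot\|_*$-balls and the portmanteau theorem give
\[
\cL_Vf=\cL_Vh=0,\qquad\cL_Vg=\delta_0,\qquad\Po\{|W(f,h)|\ge\eta\}\ge\eta .
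\]
By Fatou's lemma, for $\sigma$-almost every $E$ the conditional law of $(V,g)$ satisfies \eqref{hyp} with some finite $A$. For almost every such $E$, almost every ergodic component of $(V,f,h)$ is a stationary family. Theorem \ref{liou} gives $f=0$, a contradiction. This proves \eqref{prob}.

For fixed $R$, the entries with $\jp x\jp{y-L}\le R$ are finite in number and are covered by \eqref{prob}. The other entries contribute at most $R^{-\kappa}[\G]_{0,L}$ to $X([0,L))$. By \eqref{apw}, $X([0,L))\to0$ in probability. Its $s$-th moments are bounded and $p<s$, so its $p$-th moments tend to zero.
\end{proof}

\section{Coupling Lemma, iteration, and the proof of Theorem \ref{thm1}}\label{siter}

\subsection{Coupling Lemma}
\begin{lem}\label{coupling}
Let $I=[c,c')\subset\Lambda$ be intervals, $L=c'-c$, and $\Lambda'=\Lambda\cap(-\infty,c')$. Assume that $\G_I$, $\G_{\Lambda'}$ and $\G_\Lambda$ exist. Then for $x,y\in\Lambda$ with $x<c$ and $y\ge c'$,
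\begin{equation}\label{c1}
|\G_\Lambda(x,y)|\le C\big(X(I)+L^{-\kappa}\big)\max_{u}\frac{|\G_{\Lambda'}(x,u)|}{\jp{u-c}^b}\,\max_{v}\frac{|\G_\Lambda(v,y)|}{\jp{v-c'}^b}.
\end{equation}
Consequently, if $z\le c-L$ and $z'\ge c'+L$, then
\begin{equation}\label{c2}
\|\G_\Lambda\|_{z,z'}\le C\big(X(I)+L^{-\kappa}\big)\|\G_{\Lambda'}\|_{z,c}\|\G_\Lambda\|_{c',z'}+L^{-\kappa}[\G_\Lambda]_{z,z'}.
\end{equation}
\end{lem}

\begin{proof}
Use the resolvent identity first for $\Lambda'\subset\Lambda$ and then for $I\subset\Lambda'$. This gives
\[
\G_\Lambda(x,y)=-\sum_{u,v\in\Lambda:\ u<c,\ v\ge c'}\G_{\Lambda'}(x,u)\,T(u,v)\,\G_\Lambda(v,y),
\]
where
\[
T(u,v)=\phi(u-v)-\sum_{u',v'\in I}\phi(u-u')\G_I(u',v')\phi(v'-v).
\]
At most $n$ pairs of sites at distance $n$ straddle a given cut, and $1+2b-a=-1-\kappa$. Hence
\begin{align*}
\sum_{u<c,\ v\ge c'}\jp{u-c}^b|T(u,v)|\jp{v-c'}^b
&\le C\sum_{n>L}n^{-1-\kappa}+CX(I)\Big(\sum_{n\ge1}n^{-1-\kappa}\Big)^2\\
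&\le C\big(L^{-\kappa}+X(I)\big).
\end{align*}
This proves \eqref{c1}. If $x\ge c$ or $y<c'$, then $\jp{x-z}\jp{y-z'}\ge L$. Such entries are accounted for by the last term of \eqref{c2}.
\end{proof}

\subsection{Iteration Theorem}
We record the finitely many Green's functions needed at each scale. Let $L=L_k$, $\ell=\ell_k$ and $D=\{0,L,\dots,5L\}$.
\begin{itemize}
\item Let $Y_k$ be the maximum of $1$ and of all $[\G_{[u,v)}]_{c,c'}$ with $u,v,c,c'\in D$ and $u<v$.
\item Let $U_k$ be the largest modulus of an entry of $\G_{B_\ell(0)}$ or of one of the $\G_{[-\ell,(j+1)L)}$, $1\le j\le J$.
\end{itemize}
Put $\cM_k(E)=\E Y_k^s+\ell_k^{-2}\,\E U_k^s$. By \eqref{ap} and \eqref{apw},
\begin{equation}\label{Mk}
\sup_k\int\cM_k\,d\sigma\le C_2 .
\end{equation}
In case (H), this says that $\cM_k(E)\le C_2$ for all $k$ and $E$.

\begin{thm}\label{iter}
For every $A\ge1$ there are $\eta(A)>0$ and $k_*(A)$ such that, for all $k_0\ge k_*(A)$, the set
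\[
K(A,k_0)=\big\{E\in[-A,A]:\ \xi_{k_0}(E)\le\eta(A),\ \ \cM_{k_0+j}(E)\le A(j+1)^2\ \text{for all }j\ge0\big\}
\]
is regular.
\end{thm}

\begin{proof}
By Fatou's lemma, $\xi_k$ and $\cM_k$ are lower semicontinuous in $E$. So $K(A,k_0)$ is compact. Fix $E$ in this set and let $k\ge k_0$. All Green's functions below exist almost surely, and the constants do not depend on $E$ or $k$.

\smallskip
\noindent\textbf{Step 1: Decay of $\xi_k$.}
Write $L=L_k$, $Y=Y_k$ and $\Lambda=[0,5L)$. Put $X_1=X([L,2L))$ and $X_2=X([3L,4L))$. Apply \eqref{c2} with $I=[L,2L)$ and $(z,z')=(0,5L)$. Then apply it with $I=[3L,4L)$ and $(z,z')=(2L,5L)$. Since $X_1,X_2\le Y$ and $Y\ge1$, we obtain
\[
X(\Lambda)\le C\big(X_1X_2Y^3+L^{-\kappa}Y^4\big).
\]
The variables $X_1,X_2$ are independent and have the same law. Recall that $p=s/10$. H\"older's inequality gives
\[
\E(X_1X_2Y^3)^p\le(\E Y^s)^{3/10}\big(\E X_1^{s/7}\big)^{7/5},\qquad
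\E X_1^{s/7}\le\xi_k^{20/21}(\E Y^s)^{1/21}.
\]
Therefore
\begin{equation}\label{rec}
\xi_{k+1}\le C_3\,\cM_k\big(\xi_k^{4/3}+L_k^{-\kappa p}\big).
\end{equation}
Let $\zeta=5^{-(\kappa-1)p}<1$. Choose $\eta=\eta(A)$ small, and then $k_*=k_*(A)$ large, so that for all $j\ge0$,
\[
C_3A(j+1)^2\eta^{1/3}\zeta^{j/3}\le\frac\zeta2,\qquad C_3A(j+1)^25^{-(k_*+j)p}\le\frac{\eta\zeta}2 .
\]
Since $L_k^{-\kappa p}=\zeta^k5^{-kp}$, induction in \eqref{rec} gives $\xi_{k_0+j}\le\eta\zeta^j$. Thus $\xi_k\le CL_k^{-(\kappa-1)p}$, and Markov's inequality yields
\begin{equation}\label{markov}
\Po\{X([0,L_k))>L_k^{2-\kappa}\}\le CL_k^{-p}.
\end{equation}

\smallskip
\noindent\textbf{Step 2: The probability of a bad box.}
Write $\ell=\ell_k$ and $B=B_\ell(0)$. The intervals $I_j=[jL,(j+1)L)$, $1\le j\le J$, are disjoint and lie in $(0,\ell/2)$. By independence and \eqref{markov}, outside an event of probability $CL^{-pJ}\le C\ell^{-m-2}$, one of them satisfies $X(I_j)\le L^{2-\kappa}$. Moreover,
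\[
\Po\{U_k>\ell^\theta\}\le\cM_k\,\ell^{2-\theta s}\le A(k+1)^2\ell^{-m-2}.
\]
Outside these two events, all entries of $\G_B$ are at most $\ell^\theta$ in modulus, and \eqref{c1} gives
\[
|\G_B(0,u)|\le C\ell^{2\theta+2-\kappa}=C\ell^{-m-1}\quad\text{for }\ell/2\le u\le\ell .
\]
The law of $H$ is invariant under reflection, so the same estimate holds for $-\ell\le u\le-\ell/2$ with the same probability. When both hold, $F(E)\le C/\ell<1$ for large $k$. Hence $B$ is $E$-bad with probability at most $C(k+1)^2\ell^{-m-2}\le C\ell^{-m-3/2}$. The finitely many remaining scales are absorbed into the constant.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
(1) Fix $E_0$ and take $A\ge\max(C_2,|E_0|+1)$. By Theorem \ref{init} with $\sigma=\delta_{E_0}$, there is $k_0\ge k_*(A)$ with $\xi_{k_0}(E_0)<\eta(A)$. The function $\xi_{k_0}$ is continuous at $E_0$. Indeed, $X([0,L_{k_0}))$ is almost surely continuous at $E_0$, and its $s$-th moment is bounded uniformly in $E$. So $K(A,k_0)$ contains a neighborhood of $E_0$. Finite unions and compact subsets of regular sets are regular, and (1) follows by compactness.

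(2) Let $\sigma$ be normalized Lebesgue measure on $[-n,n]$, and let $A\ge n$. By \eqref{Mk} and Markov's inequality,
\[
\sigma\big(\R\setminus K(A,k_0)\big)\le\frac{2C_2}A+\frac1{\eta(A)}\int\xi_{k_0}\,d\sigma .
\]
Let $k_0\to\infty$, using Theorem \ref{init}, and then let $A\to\infty$. It follows that the sets $K(A,k_0)$, with $A$ a positive integer and $k_0\ge k_*(A)$, cover almost all of $\R$. \qed

\section{Proof of localization}\label{sloc}
We need Shnol's theorem in the following form.

\begin{lem}\label{shnol}
Assume $\sum_n\jp n|\phi(n)|<\infty$, and let $\nu$ be the spectral measure of $H$ at $\delta_{x_0}$. For $\nu$-almost every $E$, there is a solution of $\cL\psi=0$ with $\psi(x_0)=1$ and $|\psi(x)|\le C\jp x$.
\end{lem}

\begin{proof}
See Appendix \ref{appB}.
\end{proof}

The next lemma eliminates the energy. It requires no continuity of $\mu$.

\begin{lem}\label{two}
If $K$ is regular, $\ell=\ell_k$ and $|x-y|>2\ell$, then
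\[
\Po\{\exists E\in K:\ B_\ell(x)\text{ and }B_\ell(y)\text{ are both $E$-bad}\}\le C\ell^{-m-1/2}.
\]
\end{lem}

\begin{proof}
The function $F$ of Definition \ref{good} is rational of degree at most $2(2\ell+1)$ and vanishes at infinity. So the bad energies of a box form a union of at most $3(2\ell+1)$ compact intervals, possibly reduced to points. For each such interval $I$ which meets $K$, mark the point $\min(K\cap I)$.

Suppose that $I$ and $I'$ are bad intervals of the two boxes and that $K\cap I\cap I'\ne\emptyset$. Then the larger of their two marked points lies in $I\cap I'$. Thus one of the boxes is bad at a marked point of the other. The marked points of a box lie in $K$ and are independent of the potential in the other box. The probability is therefore at most $6(2\ell+1)C_K\ell^{-m-3/2}$.
\end{proof}

Next we record what a good box gives. Let $\Psi\ge0$ be concave and non-decreasing, and assume
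\begin{equation}\label{Psi}
|\phi(n)|\le C\jp n^{-a}e^{-\Psi(|n|)}.
\end{equation}
Put $w_\ell(t)=\exp\min\{t/\ell,\Psi(t)\}$. By concavity, $w_\ell(t+t')\le w_\ell(t)w_\ell(t')$. Let $c_u=\ell^{\theta+1}$ for $|u|<\ell/2$, and $c_u=\ell^{-m}$ for $\ell/2\le|u|\le\ell$. Define
\[
\pi_\ell(y)=1_{\{|y|>\ell\}}\sum_{|u|\le\ell}c_u|\phi(y-u)| .
\]
If $B_\ell(x)$ is $E$-good, then $|\G_{B_\ell(x)}(x,x+u)|\le c_u$, and Poisson's identity gives
\begin{equation}\label{poisson}
|f(x)|\le\sum_{|u|\le\ell}c_u|(\cL f)(x+u)|+\sum_y\pi_\ell(y)|f(x+y)| .
\end{equation}
For $|u|\le\ell$ we have $\jp yw_\ell(|y|)\le C\ell\jp{y-u}e^{\Psi(|y-u|)}$. Since $a\ge\theta+m+4$, it follows that
\begin{equation}\label{kernel}
\begin{split}
\sum_y\pi_\ell(y)\jp yw_\ell(|y|)&\le C\ell\sum_{|u|\le\ell<|y|}c_u\jp{y-u}^{1-a}\\
&\le C\ell\big(\ell^{-m}+\ell^{\theta+4-a}\big)\le C\ell^{1-m}.
\end{split}
\end{equation}
Let $\ell(x)$ be the least $\ell_k$ with $\ell_k^m\ge2|x|$. For large $|x|$ it is comparable to $|x|^{1/m}$.

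\begin{lem}\label{decay}
Let $K$ be regular. Assume \eqref{Psi}, with $\Psi(t)\ge\log(1+t)$ and $\Psi(t)=o(t^{1-1/m})$. Then almost surely the following holds. Whenever $E\in K$, $\cL\psi=0$, $\psi\ne0$ and $|\psi(x)|\le C\jp x$, for all large $|z|$ the box $B_{\ell(z)}(z)$ is $E$-good and
\begin{equation}\label{dec}
|\psi(z)|\le C_\psi\sup\big\{\jp te^{-\Psi(t)}:\ t\ge|z|-3\ell(z)\big\}.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal A_k(x_0)=\{x:2\ell_k<|x-x_0|\le\ell_k^m\}$. Consider the event that, for some $E\in K$ and some $x\in\mathcal A_k(x_0)$, both $B_{\ell_k}(x_0)$ and $B_{\ell_k}(x)$ are $E$-bad. By Lemma \ref{two}, it has probability at most $C\ell_k^{-1/2}$. By the Borel-Cantelli lemma, almost surely, for each $x_0$ it occurs for only finitely many $k$. Fix such a potential.

Let $E$ and $\psi$ be as in the statement, and choose $x_0$ with $\psi(x_0)\ne0$. If $B_{\ell_k}(x_0)$ is $E$-good, then \eqref{poisson} and \eqref{kernel} give $|\psi(x_0)|\le C\ell_k^{1-m}$. So this box is bad for all large $k$. Hence, for all large $k$, every box $B_{\ell_k}(x)$ with $x\in\mathcal A_k(x_0)$ is good.

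Let $|z|$ be large and write $\ell=\ell_k=\ell(z)$. Then $z\in\mathcal A_k(x_0)$, which proves the first assertion. Set
\[
Q=\sup_x\frac{|\psi(x)|}{w_\ell(|x-z|)}.
\]
This is finite because $w_\ell(t)\ge1+t/\ell$. For $x\in\mathcal A_k(x_0)$, \eqref{poisson} and \eqref{kernel} give
\[
|\psi(x)|\le Q\,w_\ell(|x-z|)\sum_y\pi_\ell(y)w_\ell(|y|)\le\tfrac12Q\,w_\ell(|x-z|).
\]
So $Q$ equals the supremum over $x\notin\mathcal A_k(x_0)$. For these $x$, the distance $t=|x-z|$ satisfies $t\ge|z|-3\ell\ge|z|/2$. Hence $|\psi(x)|\le C\jp t$. Also $\ell\le Ct^{1/m}$, so $w_\ell(t)=e^{\Psi(t)}$. As $|\psi(z)|\le Q$, this proves \eqref{dec}.
\end{proof}

\begin{proof}[Proof of the pure point spectrum and the upper bounds in Theorems \ref{thm2} and \ref{thm3}]
Take $m\ge2$ with $1-1/m>\beta$, where $\beta$ is as in Definition \ref{rate}. Take $s=\lambda/2$ for Theorem \ref{thm2} and $s=1/2$ for Theorem \ref{thm3}. By Theorem \ref{thm1}, countably many regular sets have union $\R\setminus\mathcal Z$. Here $\mathcal Z$ is empty in the first case and null in the second.

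For $0<\gamma'<\gamma_\Phi(\phi)$, Lemma \ref{decay} applies with $\Psi=\gamma'\Phi+C$. By concavity, $\Phi(|z|-3\ell(z))\ge(1-o(1))\Phi(|z|)$. Since $\log t=o(\Phi(t))$, \eqref{dec} gives $\gamma_\Phi(\psi)\ge\gamma'$. Let $\gamma'$ increase to $\gamma_\Phi(\phi)$ along a sequence. We find that, almost surely, every non-zero solution of size $O(\jp x)$ at an energy outside $\mathcal Z$ is an eigenfunction with $\gamma_\Phi(\psi)\ge\gamma_\Phi(\phi)$. By Lemma \ref{shnol}, the spectral measure of each $\delta_{x_0}$, restricted to $\R\setminus\mathcal Z$, is carried by the countable set of eigenvalues.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} {\rm(2)}]
Take $s=\lambda/2$ and any integer $m\ge q+2$. Then $I$ is regular. The sum over $j$ is at most $1$, so we may assume that $|x-y|$ is large. Let $\ell$ be the largest $\ell_k$ with $2\ell_k<|x-y|$.

Outside the event in Lemma \ref{two}, for each $E_j\in I$ one of $B_\ell(x)$ and $B_\ell(y)$ is $E_j$-good. By \eqref{poisson} and \eqref{kernel} with $\Psi=0$, the indices for which $B_\ell(x)$ is good contribute at most
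\[
\sum_u\pi_\ell(u)\sum_j|\psi_j(x+u)\psi_j(y)|\le\sum_u\pi_\ell(u)\le C\ell^{1-m}.
\]
The other indices are handled in the same way. The expectation is thus at most $C\ell^{1-m}\le C\jp{x-y}^{-q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Take $m=2$ and $s=40\lambda/41$. Then \eqref{par} gives $a=40/s+17\le58/\lambda$. Apply Theorem \ref{thm1} and Lemma \ref{decay} with $\Psi(t)=(r-a)\log(1+t)$. We obtain $|\psi(z)|\le C_\psi\jp z^{1+a-r}\le C_\psi\jp z^{-r+59/\lambda}$, which is square summable. Lemma \ref{shnol} finishes the proof as before.
\end{proof}

\section{The exact decay rate}\label{srate}
It remains to prove simplicity of the eigenvalues and the equality of decay rates. In this section $\gamma_\Phi(\phi)>0$ and $\mu$ has no atoms. Except in Lemma \ref{generic} (1), we also assume that $\mu$ has a finite moment of some positive order. Then $V$ is almost surely polynomially bounded, so $\cL$ acts continuously on $\Sch$, and by duality on $\Sch'$.

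For absolutely continuous $\mu$, simplicity in the Anderson model goes back to Simon \cite{Sim94}. The following argument needs only the absence of atoms.

\begin{lem}\label{generic}
Fix a bounded sequence $h$. Almost surely:
\begin{enumerate}
\item every eigenvalue of $H$ is simple;
\item if $\psi\in\Sch$ is an eigenfunction with eigenvalue $E$, and $u\in\Sch'$ satisfies $\cL u=h$ and $(\psi,u)=0$, then $\psi(y)u(y)=0$ for all $y$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a site $y$ and the potential off $y$, and let $v=V(y)$ vary. If $\psi$ and $\psi'$ are eigenfunctions for the parameters $(v,E)$ and $(v',E')$, then
\begin{equation}\label{fh}
(E'-E)(\psi',\psi)=(v'-v)\psi'(y)\psi(y).
\end{equation}

(1) Consider the tuples $(v,E,\psi_1,\psi_2)\in\R^2\times\ell^2\times\ell^2$ in which $\psi_1,\psi_2$ are normalized eigenfunctions for $(v,E)$ with $\psi_1(y)\ne0=\psi_2(y)$. A multiple eigenvalue produces such a tuple for some $y$. Take a second tuple close to a given one. Applied to the second eigenfunctions, \eqref{fh} gives $E'=E$. Applied to the first ones, it then gives $v'=v$. So $v$ is locally constant on the set of tuples.

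(2) Consider the tuples $(v,E,\psi)\in\R^2\times\Sch$ in which $\psi$ is a normalized eigenfunction and some $u$ as in the statement has $\psi(y)u(y)\ne0$. For each of them, $(\psi,h)=(\cL\psi,u)=0$. Suppose that such tuples $(v_n,E_n,\psi_n)$, with $v_n\ne v$, converge to such a tuple $(v,E,\psi)$. Let $\cL$ and $u$ belong to the limit. Then
\[
0=(\psi_n,h)=(\cL\psi_n,u)=(E_n-E)(\psi_n,u)-(v_n-v)\psi_n(y)u(y).
\]
By \eqref{fh}, $(E_n-E)/(v_n-v)\to\psi(y)^2$. Also $(\psi_n,u)\to(\psi,u)=0$. Dividing by $v_n-v$ gives $\psi(y)u(y)=0$, a contradiction. So $v$ is again locally constant.

In both cases the tuples form a separable metric space, so only countably many values of $v$ occur. These values have $\mu$-measure zero. The exceptional sets of potentials are projections of Borel sets, so they are measurable for the completion of $\Po$. Fubini's theorem and a union over $y$ finish the proof.
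\end{proof}

Next we invert $\cL$ on the orthogonal complement of an eigenfunction.

\begin{lem}\label{reduced}
Almost surely, for every eigenvalue $E\notin\mathcal Z$ with normalized eigenfunction $\psi$, there is a continuous symmetric operator $\cR$ on $\Sch$ whose extension to $\Sch'$ satisfies
\begin{equation}\label{R}
\cL\cR h=h-(\psi,h)\psi,\qquad(\psi,\cR h)=0\qquad(h\in\Sch').
\end{equation}
\end{lem}

\begin{proof}
Take $m$ and $\Psi=\gamma'\Phi+C$ as in \S\ref{sloc}. By Lemma \ref{decay}, \eqref{poisson} holds with $\ell=\ell(x)$ for all large $|x|$.

Let $q\in\R$. For $|y|\le|x|/2$ we have $\jp x^q\jp{x+y}^{-q}\le C_q$. For $|y|>|x|/2$ we have $\jp x^q\jp{x+y}^{-q}\le\jp y^{|q|}\le C_qw_\ell(|y|)$, because there $w_\ell=e^\Psi$. Also $\ell^{1-m}\le C\jp x^{-1/2}$. Thus \eqref{poisson} and \eqref{kernel} give
\begin{equation}\label{ell}
\jp x^q|f(x)|\le C_q\|\cL f\|_{q+\theta+2}+C_q\jp x^{-1/2}\|f\|_q .
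\end{equation}
After enlarging $C_q$, this holds for all $x$.

Iterating \eqref{ell} shows that every solution of $\cL f=0$ in $\Sch'$ belongs to $\Sch$. By Lemma \ref{generic} (1), it is a multiple of $\psi$. We claim that for $q\ge0$,
\begin{equation}\label{coer}
\|f\|_q\le C'_q\|\cL f\|_{q+\theta+2}\quad\text{for all }f\in\Sch_0:=\{f\in\Sch:(\psi,f)=0\}.
\end{equation}
Otherwise, take $f_n\in\Sch_0$ with $\|f_n\|_q=1$ and $\|\cL f_n\|_{q+\theta+2}\to0$. By \eqref{ell}, for large $n$ the supremum defining $\|f_n\|_q$ is attained in a fixed finite set. A pointwise subsequential limit is then a non-zero bounded solution orthogonal to $\psi$, which is impossible.

By \eqref{coer}, $\cL$ is an isomorphism of $\Sch_0$ onto the closed subspace $\cL\Sch$. The annihilator of this subspace in $\Sch'$ is $\R\psi$, so $\cL\Sch=\Sch_0$ by the Hahn-Banach theorem. Let $\cR$ be the inverse of $\cL$ on $\Sch_0$, and let $\cR\psi=0$. For $f,g\in\Sch$,
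\[
(\cR f,g)=(\cR f,\cL\cR g)=(\cL\cR f,\cR g)=(f,\cR g).
\]
So $\cR$ extends to $\Sch'$ by $(\cR h)(x)=(\cR\delta_x,h)$, and \eqref{R} follows by duality.
\end{proof}

\begin{lem}\label{wave}
Fix $\vartheta\in\R$. Almost surely, every eigenfunction $\psi$ with eigenvalue outside $\mathcal Z$ satisfies $\hat\psi(\vartheta):=\sum_x\psi(x)e^{i\vartheta x}\ne0$.
\end{lem}

\begin{proof}
Apply Lemma \ref{generic} to all $h=\delta_y$, and to $h(x)=\cos\vartheta x$ and $h(x)=\sin\vartheta x$. Let $S=\{x:\psi(x)\ne0\}$. For any of these $h$, \eqref{R} and Lemma \ref{generic} (2) show that
\begin{equation}\label{imp}
(\psi,h)=0\ \Longrightarrow\ 1_S\cR h=0 .
\end{equation}
Taking $h=\delta_y$ with $y\notin S$ gives $\cR(x,y)=0$ for $x\in S$ and $y\notin S$. Since $\cR$ is symmetric, it commutes with $1_S$.

Suppose that $\hat\psi(\vartheta)=0$. Since $\psi$ is real, \eqref{imp} gives $\cR(1_Sh)=0$ for both the cosine and the sine. Applying $\cL$ and using $(\psi,1_Sh)=(\psi,h)=0$, we get $1_Sh=0$ for both. This is impossible, as $S\ne\emptyset$.
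\end{proof}

\begin{proof}[Completion of the proofs of Theorems \ref{thm2} and \ref{thm3}]
Simplicity is Lemma \ref{generic} (1). For the equality of rates, we may assume $\gamma:=\gamma_\Phi(\phi)<\infty$. Let
\[
\mathscr A_{\gamma'}=\Big\{f\in\mathbb C^\Z:\ \sum_x|f(x)|e^{\gamma'\Phi(|x|)}<\infty\Big\},\qquad
\mathscr A=\bigcup_{\gamma'>\gamma}\mathscr A_{\gamma'}=\{f:\gamma_\Phi(f)>\gamma\}.
\]
Since $\Phi$ is subadditive, each $\mathscr A_{\gamma'}$ is a Banach algebra under convolution. Since $\Phi(t)/t\to0$, its characters are exactly the maps $f\mapsto\hat f(\vartheta)$, $\vartheta\in\R/2\pi\Z$ (Gelfand-Raikov-Shilov \cite{GRS64}).

Let $\mathscr I=\{f\in\mathscr A:\phi*f\in\mathscr A\}$. This set is non-random. We claim that the functions $\hat f$, $f\in\mathscr I$, have a common zero $\vartheta$. If not, by compactness there are $f_1,\dots,f_n\in\mathscr I$ whose transforms have no common zero. Choose $\gamma'>\gamma$ such that all $f_i$ and $\phi*f_i$ lie in $\mathscr A_{\gamma'}$. No maximal ideal of $\mathscr A_{\gamma'}$ contains all the $f_i$. Hence $\sum_ig_i*f_i=\delta_0$ for some $g_i\in\mathscr A_{\gamma'}$. But then $\phi=\sum_ig_i*(\phi*f_i)\in\mathscr A_{\gamma'}$, contrary to the definition of $\gamma$.

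Apply Lemma \ref{wave} with this $\vartheta$. Suppose that an eigenfunction $\psi$ with eigenvalue $E\notin\mathcal Z$ satisfies $\gamma_\Phi(\psi)>\gamma$. Since $V$ is polynomially bounded, $\phi*\psi=(E-V)\psi\in\mathscr A$. Thus $\psi\in\mathscr I$ and $\hat\psi(\vartheta)=0$, which contradicts Lemma \ref{wave}.
\end{proof}

\appendix
\section{}\label{appA}
\begin{proof}[Proof of Lemma \ref{limit}]
Let $u$ be one of the $f_i$ or $g_i$. If $|t|\le M<|x|$, then $\jp{x+t}\le2\jp x$. Hence, for $|t|\le M$,
\[
\|\tau^tu\|_*^s\le\sum_{|x|\le M}\jp x^{-2}|u(x+t)|^s+4\|u\|_*^s .
\]
So the averages of $\|\tau^{\pm t}u\|_*^s$ over $1\le t\le M_j$ are bounded in $j$. The $V$-marginals converge by typicality. The empirical measures are therefore tight in the product topology. Any limit is shift invariant and has the given family as a marginal. It satisfies (2) by lower semicontinuity.

Fix a site $x$ and $R>0$. Consider the set of configurations for which:
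\begin{itemize}
\item all the sequences $f_i,g_i$ have $\|\cdot\|_*\le R$;
\item they all solve the homogeneous equation at $x$;
\item their Wronskians $W_0$ equal the original values of $W_\pm$.
\end{itemize}
This set is closed. For the shifted configuration, the last condition holds for every $t\ge1$, and the second fails for at most one $t$. So the $j$-th empirical measure of the set is at least $1-CR^{-s}-1/M_j$. By the portmanteau theorem, its limiting measure is at least $1-CR^{-s}$. Letting $R\to\infty$ proves (3), and shows that all the limiting sequences are solutions.

Finally, the given family is ergodic, so it is also the marginal of almost every ergodic component of the limit. Almost every component has finite $s$-th moments, by (2), and is carried by solutions. This proves (1).
\end{proof}

\section{}\label{appB}
\begin{proof}[Proof of Lemma \ref{shnol}]
Let $\nu_x(A)=(\delta_x,1_A(H)\delta_{x_0})$ and $\psi_E(x)=\frac{d\nu_x}{d\nu}(E)$. The function $E\mapsto\psi_E(x)$ represents in $L^2(\nu)$ the projection of $\delta_x$ onto the cyclic subspace of $\delta_{x_0}$. Thus $\int|\psi_E(x)|^2d\nu\le1$. It follows that $\sum_x\jp x^{-2}|\psi_E(x)|^2<\infty$ for $\nu$-almost every $E$. Clearly $\psi_E(x_0)=1$.

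The identity $H\delta_x=V(x)\delta_x+\sum_y\phi(x-y)\delta_y$ gives
\[
E\,d\nu_x=V(x)\,d\nu_x+\sum_y\phi(x-y)\,d\nu_y,
\]
where the sum converges in total variation. Taking densities with respect to $\nu$ yields $\cL\psi_E=0$.
\end{proof}

\end{document}
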